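\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\bc}{\mathbb{C}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\bn}{\mathbb{N}}
\newcommand{\Lg}{\mathfrak{g}}
\newcommand{\Ls}{\mathfrak{s}}
\newcommand{\Ln}{\mathfrak{n}}
\newcommand{\Lhs}{\widehat{\mathfrak{s}}}
\newcommand{\Lhn}{\widehat{\mathfrak{n}}}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\Fock}{\mathsf{F}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Exp}{Exp}
\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{coro}{Corollary}
\def\proof{\noindent{\it Proof. }}
\def\endpf{\hfill$\bullet$\vskip 5pt}

\begin{document}
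\title{Weyl modules, KR-modules, fusion products and Kac polynomials
for Kac--Moody algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
We determine the Weyl modules and the fusion products of Kirillov--Reshetikhin
modules for the current algebra of an arbitrary symmetrizable Kac--Moody algebra,
the current algebra being defined by its Drinfeld type presentation. Each of these
modules is generated by one lattice vector in a Fock space, and its graded character
is a quotient of two fermionic sums. The fusion products are associative and
independent of the parameters.

For every symmetric Cartan matrix it follows that the Weyl modules are the homology
groups of Nakajima's quiver varieties, and that the centre conjecture for
cyclotomic quiver Hecke algebras holds over $\bc$. Letting the highest weight
go to infinity, we find that the graded root multiplicities of the current algebra
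are given by Kac polynomials. This extends these polynomials, with their
positivity, to all symmetrizable types.
\end{abstract}
\tableofcontents

\section{Introduction}
Let $\Lg$ be the Kac--Moody algebra of a symmetrizable generalized Cartan matrix
$C=(a_{ij})_{i,j\in I}$. For finite dimensional $\Lg$, Chari and Pressley \cite{CP}
introduced the Weyl modules, the universal finite dimensional highest weight modules
for $\Lg\otimes\bc[t]$, and conjectured that their dimension is multiplicative in
the highest weight. Fourier and Littelmann \cite{FoL} explained this in simply laced
type: Weyl modules and Kirillov--Reshetikhin modules are affine Demazure modules, and
Demazure modules of a fixed level are closed under fusion.

Their argument needs the affine Weyl group, which has no counterpart when
$\Lg$ is infinite dimensional. The questions remain, however. For every symmetric $C$,
the homology of quiver varieties \cite{Nak,V} and the cocentres of cyclotomic quiver Hecke
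algebras \cite{SVV} are cyclic highest weight modules for one and the same Lie algebra
$\Ls$. It has Chevalley generators $e_{i,r},f_{i,r},h_{i,r}$, $r\ge0$, subject to the
relations of section~\ref{current}, and we call it the {\it current algebra} of $C$.
In finite type $\Ls=\Lg\otimes\bc[t]$, and in untwisted affine type $\Ls$ is the polynomial half
of a toroidal Lie algebra \cite{MRY,GRW}. The purpose of this paper is to determine the
Weyl modules of $\Ls$, and the size of $\Ls$ itself, for every symmetrizable $C$.

To a finitely supported family $\nn=(n_{i,l})_{i\in I,\,l\ge1}$ of nonnegative
integers we attach an $\Ls$-module $W(\nn)$, given by generators and relations.
It is the Weyl module $W(\lam)$ if $n_{i,1}=\lam_i$ and all other entries vanish. It is the
Kirillov--Reshetikhin module $KR(l\om_i)$ if $n_{i,l}=1$ is the only nonzero entry. We also attach
to $\nn$ a lattice vector in a Fock space on which $\Ls$ acts by vertex operators, and we
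write $D(\nn)$ for the submodule it generates. In type {\tt ADE}, the modules $D(\nn)$
corresponding to $W(\lam)$ and $KR(l\om_i)$ are the Demazure modules $D(1,\lam)$ and $D(l,\om_i)$ of \cite{FoL}.
\vskip 5pt\noindent
{\bf Theorem A}
{\it For every symmetrizable $C$ and every $\nn$, the $\Ls$-modules $W(\nn)$ and $D(\nn)$ are isomorphic.}
\vskip 5pt
Choose positive integers $d_i$ with $d_ia_{ij}=d_ja_{ji}$, and put
\begin{equation}\label{Bp}
B_{ik,jl}=\frac{a_{ij}}{d_j}\min(d_ik,d_jl),\qquad p_{i,k}=\sum_l\min(k,l)\,n_{i,l}.
\end{equation}
Write $(q^{-1})_m=(1-q^{-1})\cdots(1-q^{-m})$. Summing over all finitely supported
families $m=(m_{i,k})$ of nonnegative integers, we define
\begin{equation}\label{Zn}
Z_\nn=\sum_m q^{\,\sum p_{i,k}m_{i,k}-\frac12\sum B_{ik,jl}m_{i,k}m_{j,l}}
\prod_{i,k}\frac{x_i^{k\,m_{i,k}}}{(q^{-1})_{m_{i,k}}}.
\end{equation}
\vskip 5pt\noindent
{\bf Theorem B}
{\it The weight spaces of $W(\nn)$ are finite dimensional, and its graded character is $Z_\nn/Z_0$.}
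\vskip 5pt
The next result is the conjecture of Feigin and Loktev \cite{FeL} for this class of modules.
\vskip 5pt\noindent
{\bf Theorem C}
{\it If $\nn=\nn^1+\ldots+\nn^r$, then $W(\nn)\simeq W(\nn^1)*\cdots*W(\nn^r)$ for every
choice of pairwise distinct parameters. In particular, the fusion product of
Kirillov--Reshetikhin modules is associative and independent of the parameters.}
\vskip 5pt
The dimension formula of Chari and Pressley therefore holds in all types.
\vskip 5pt\noindent
{\bf Corollary A}
{\it Every local Weyl module of highest weight $\lam=\sum\lam_i\om_i$, graded or not, has the
character $\prod_i(\ch W(\om_i))^{\lam_i}$.}
\begin{rem}\rm
In finite type, Corollary~A and the fusion decomposition of Weyl modules are due to
\cite{CP,CL,FoL,Na1}. Theorem~C is then due to \cite{AK,DK,Na2}, and our relations
for $W(\nn)$ are those of \cite{CV,Na2}. For toroidal algebras, Weyl modules were introduced in
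\cite{CLe}, and Kodera \cite{Ko} determined those of level one in simply laced type. We know of no
earlier result of this kind in indefinite type. See \cite{KM} for a recent account of the
Feigin--Loktev conjecture.
\end{rem}
Suppose now that $C$ is symmetric. Let $\mathfrak M(\beta,\lam)$ be Nakajima's quiver variety,
$\mathfrak L(\beta,\lam)$ its Lagrangian fibre, and $R^\lam_\beta$ the cyclotomic quiver Hecke algebra
over $\bc$, with the parameters specified in section~\ref{symmetric}.
\vskip 5pt\noindent
{\bf Corollary B}
{\it For every symmetric $C$, the $\Ls$-module $\bigoplus_\beta H_*(\mathfrak L(\beta,\lam))$ is the Weyl
module $W(\lam)$.}
\vskip 5pt\noindent
{\bf Corollary C}
{\it Let $C$ be symmetric and $R^\lam_\beta\ne0$. The centre of $R^\lam_\beta$ consists of the
symmetric polynomials in the dots, and it is isomorphic as a graded ring to
$H^*(\mathfrak M(\beta,\lam))$.}
\begin{rem}\rm
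In type {\tt ADE}, Corollary~B is known, see \cite{KN}, and Corollary~C was proved in \cite{SVV,BHLW}.
The statement on symmetric polynomials is known as the centre conjecture. Hu and Shi
\cite{HS} proved it in affine type {\tt A}. Our argument also reproves the Kirwan surjectivity theorem
of McGerty and Nevins \cite{MN} for quivers without loops.
\end{rem}
Let $\Ln\subset\Ls$ be the subalgebra generated by the $f_{i,r}$, and let $\Ln_\beta$ be its part of weight $-\beta$.
With $\Exp$ the plethystic exponential, define rational functions $A_\beta(q)$ by
\begin{equation}\label{Adef}
Z_0=\Exp\Big(\sum_{\beta>0}\frac{A_\beta(q)}{q-1}\,x^\beta\Big).
\end{equation}
\vskip 5pt\noindent
{\bf Theorem D}
{\it For every symmetrizable $C$, the graded dimension of $\Ln_\beta$ is $A_\beta(q)/(1-q)$.
Each $A_\beta$ is a polynomial with nonnegative integer coefficients, and $A_\beta(0)$ is the
multiplicity of the root $\beta$ in $\Lg$.}
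\begin{rem}\rm
For symmetric $C$, equation (\ref{Adef}) is Hua's formula \cite{Hua} for the Kac polynomials of the quiver. The
last sentence of Theorem~D then consists of Kac's two conjectures, proved by geometric methods in
\cite{CBV,Ha,HLR}. Lie algebras whose characters are Kac polynomials have been constructed
geometrically, see \cite{Da,BD}. What Theorem~D adds is a Lie algebra given by Serre
relations, an elementary proof, and the non-symmetric case.
\end{rem}
\begin{rem}\rm
The results concern $\Ls$. Its quotient $[\Lg,\Lg]\otimes\bc[t]$ only accounts for the constant terms
$A_\beta(0)$, and we make no claim about the Weyl modules of this quotient in infinite type.
Corollary~C is proved only in characteristic zero.
\end{rem}
We induce $W(\nn)$ to the loop algebra and describe the dual of the induced module by rational
functions. The filtration of such function spaces by diagonals is due to Feigin and Stoyanovsky \cite{FS},
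and it was used for fusion products in \cite{AK}. The lower bound adapts an idea of Georgiev \cite{Ge}, and the
vertex operators are those of \cite{Fr,Bo,MRY}. Related work includes Mozgovoy's comparison of fermionic
forms with quiver varieties \cite{Mo}, the vertex algebra approach to Donaldson--Thomas invariants
\cite{DM}, and the shuffle algebras of \cite{Ne}. Two further points make the proof work in all types.
Induction multiplies all characters by the same factor $Z_0$, so no root system and no Weyl group is needed.
And every symmetrizable matrix has an unfolding, by overlapping intervals, for which the
upper bound is attained.

Section~\ref{basics} collects the definitions. Theorems~A--C and the corollaries are proved in
section~\ref{connections}, and Theorem~D in section~\ref{limit}. Only Corollaries~B and~C rely on geometry
or on categorification.

\section{Notation and basics}\label{basics}
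\subsection{Current algebras and loop algebras}\label{current}
Put $b_{ij}=a_{ij}/d_j$, so that $b_{ij}=b_{ji}$. Let $\Lhs$ be the Lie algebra generated by
$e_{i,r},f_{i,r},h_{i,r}$ ($i\in I$, $r\in\bz$) and a central element $K$, with the relations
\begin{gather*}
[h_{i,r},h_{j,s}]=r\,b_{ij}\,\delta_{r,-s}K,\qquad
[e_{i,r},f_{j,s}]=\delta_{ij}\big(h_{i,r+s}+r\,d_i^{-1}\delta_{r,-s}K\big),\\
[h_{i,r},e_{j,s}]=a_{ij}e_{j,r+s},\qquad [h_{i,r},f_{j,s}]=-a_{ij}f_{j,r+s},\\
[e_{i,r},e_{i,s}]=0=[f_{i,r},f_{i,s}],\\
\ad e_{i,r_0}\cdots\ad e_{i,r_m}(e_{j,s})=0=\ad f_{i,r_0}\cdots\ad f_{i,r_m}(f_{j,s})
\quad(i\ne j,\ m=-a_{ij}).
\end{gather*}
The current algebra $\Ls$ is defined by the generators with $r\ge0$ and the same relations, in which
$K$ no longer occurs. Both algebras are graded by the root lattice, and by the {\it degree}, for which a
generator with index $r$ has degree $r$. Let $\Ln\subset\Ls$ and $\Lhn\subset\Lhs$ be the subalgebras
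generated by the $f_{i,r}$. The relations show that $\Ls$ is the sum of $\Ln$ and the subalgebra generated by
the $e_{i,r}$ and $h_{i,r}$.

For $g=\sum g_rt^r$ we write $f_i(g)=\sum g_rf_{i,r}$, and likewise for $e_i$ and $h_i$. For $c\in\bc$
the substitution $t\mapsto t+c$ defines an automorphism $\varphi_c$ of $\Ls$.
\begin{lem}\label{inject}
The natural map $\Ls\to\Lhs$ is injective.
\end{lem}
\proof
In the completion of $\Ls$ by degree, the elements $e_i(g),f_i(g),h_i(g)$ are defined for all $g\in\bc[[t]]$.
So $K\mapsto0$, $f_{i,r}\mapsto f_i((1+t)^r)$, and likewise for $e_i,h_i$, defines a homomorphism from
$\Lhs$ to this completion. Its composition with $\Ls\to\Lhs$ is $\varphi_1$.
\endpf
We thus regard $\Ln$ as a subalgebra of $\Lhn$. We use the series
$$
f_i[z]=\sum_{r\in\bz}f_{i,r}z^{-r-1},\qquad f_i^+[z]=\sum_{r\ge0}f_{i,r}z^{-r-1},
$$
and we define $X_i(k,s)\in U(\Ln)$ for $k\ge1$, $s\ge0$ by
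$$
f_i^+[z]^k=\sum_{s\ge0}X_i(k,s)\,z^{-k-s}.
$$

\subsection{Weyl modules and KR-modules}
For $\nn$ as in the introduction put $\lam_i=\sum_l l\,n_{i,l}$. The numbers $p_{i,k}$ of (\ref{Bp})
are nondecreasing in $k$ and additive in $\nn$.
\begin{defn}
$W(\nn)$ is the $\Ls$-module generated by a vector $v$ with the relations $e_{i,r}v=0$,
$h_{i,r}v=\delta_{r,0}\lam_iv$ and
\begin{equation}\label{rel}
X_i(k,s)\,v=0\qquad\text{whenever } k+s>p_{i,k}.
\end{equation}
$W'(\nn)$ is the $\Ln$-module generated by a vector $v$ with the relations (\ref{rel}) alone.
\end{defn}
Let $N$ be a cyclic graded module of this kind and $\beta=\sum\beta_i\al_i$. We write $N_\beta$ for the
part of $N$ whose weight lies $\beta$ below that of $v$, and $N_{\beta,d}$ for its component of degree $d$.
The graded character is $\ch_qN=\sum\dim N_{\beta,d}\,q^dx^\beta$, where $x^\beta=\prod x_i^{\beta_i}$.
Its value at $q=1$ is denoted by $\ch N$.

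If $n_{i,l}=1$ is the only nonzero entry, then (\ref{rel}) amounts to $f_{i,0}^{l+1}v=f_{i,1}v=0$ and
$f_{j,0}v=0$ for $j\ne i$. These are the relations of $KR(l\om_i)$. If $n_{i,l}=0$ for all $l>1$, then $p_{i,k}=\lam_i$.
In this case (\ref{rel}) amounts to the relations $f_{i,0}^{\lam_i+1}v=0$ of the Weyl module $W(\lam)$, by the
following lemma of Garland \cite{Ga}, see also \cite{CV}.
\begin{lem}\label{garland}
Let $w$ be a vector in an $\mathfrak{sl}_2\otimes\bc[u]$-module such that $(e\otimes u^r)w=0$,
$(h\otimes u^r)w=\delta_{r,0}\,m\,w$ and $f^{m+1}w=0$. If $k\ge1$ and $k+s>m$, then
$$
\sum_{r_1+\ldots+r_k=s}(f\otimes u^{r_1})\cdots(f\otimes u^{r_k})\,w=0 .
$$
\end{lem}
\proof
Let $\sigma,\tau$ be formal variables and $a=1+\sigma\tau u$. The identity
$$
\begin{pmatrix}1&\sigma u\\0&1\end{pmatrix}\begin{pmatrix}1&0\\ \tau&1\end{pmatrix}
=\begin{pmatrix}1&0\\ \tau/a&1\end{pmatrix}\begin{pmatrix}a&0\\0&1/a\end{pmatrix}
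\begin{pmatrix}1&\sigma u/a\\0&1\end{pmatrix}
$$
gives $\exp(\sigma\,e\otimes u)\exp(\tau f)\,w=\exp(\tau f\otimes a^{-1})\,w$. Compare the coefficients of
$\sigma^s\tau^{k+s}$.
\endpf

\subsection{Vertex operators and the modules $D(\nn)$}\label{fock}
Let $L$ be a positive common multiple of the $d_i$ such that $L\ge d_il$ whenever $n_{i,l}\ne0$. For each $i$ we cut
the interval $(0,L]$ into the {\it layers} $J_{i,s}=((s-1)d_i,sd_i]$, $1\le s\le L/d_i$. Let $\widetilde Q$ be
the lattice with basis $\gamma_{i,s}$ and bilinear form
$$
(\gamma_{i,s},\gamma_{j,s'})=b_{ij}\cdot\text{length}(J_{i,s}\cap J_{j,s'}).
$$
These numbers are integers, because the length is an integral combination of $d_i$ and $d_j$. They equal
$2\delta_{s,s'}$ for $i=j$, and they are $\le0$ for $i\ne j$. Moreover,
\begin{equation}\label{sums}
\sum_s(\gamma_{i,s},\gamma_{j,s'})=a_{ij},\qquad
\sum_{s\le k,\;s'\le l}(\gamma_{i,s},\gamma_{j,s'})=B_{ik,jl}.
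\end{equation}
Define a linear form $\Lam$ on $\widetilde Q$ by $\Lam(\gamma_{i,s})=\sum_{l\ge s}n_{i,l}$. These values
are nonincreasing in $s$, and
\begin{equation}\label{Lamsum}
\sum_{s\le k}\Lam(\gamma_{i,s})=p_{i,k}.
\end{equation}

The Fock space is
$$
\Fock=\bigoplus_{\eta\in\widetilde Q}\bc[\gamma_{i,s}(-r):r\ge1]\,e^{\Lam+\eta}.
$$
For $\gamma\in\widetilde Q$ and $r>0$, the operator $\gamma(-r)$ is multiplication, and $\gamma(r)$ is the derivation with
$\gamma'(-r')\mapsto r\delta_{r,r'}(\gamma,\gamma')$. The operator $\gamma(0)$ acts on the summand $\eta$ by
$\Lam(\gamma)+(\gamma,\eta)$. Choose a bimultiplicative $\epsilon:\widetilde Q\times\widetilde Q\to\{\pm1\}$
with $\epsilon(\gamma,\gamma)=(-1)^{(\gamma,\gamma)/2}$, and put
$e_\gamma e^{\Lam+\eta}=\epsilon(\gamma,\eta)e^{\Lam+\eta+\gamma}$. The vertex operators are
$$
\Gamma_\gamma(z)=\exp\Big(\sum_{r>0}\frac{\gamma(-r)}rz^r\Big)
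\exp\Big(-\sum_{r>0}\frac{\gamma(r)}rz^{-r}\Big)e_\gamma z^{\gamma(0)}.
$$
We recall their standard properties \cite[Chapter 5]{Kac}, for which the form need not be nondegenerate. They are mutually
local, and $\Gamma_\gamma$ commutes with $\Gamma_{\gamma'}$ if $(\gamma,\gamma')\ge0$. We have
$[\gamma'(r),\Gamma_\gamma(z)]=(\gamma',\gamma)z^r\Gamma_\gamma(z)$. If $(\gamma,\gamma)=2$, the modes of
$\Gamma_\gamma$ and $-\Gamma_{-\gamma}$ generate $\widehat{\mathfrak{sl}}_2$ at level one. Finally,
\begin{multline}\label{product}
\Gamma_{\eta_1}(z_1)\cdots\Gamma_{\eta_N}(z_N)\,e^\Lam\\
=\pm\prod_{a<b}(z_a-z_b)^{(\eta_a,\eta_b)}\prod_az_a^{\Lam(\eta_a)}
\exp\Big(\sum_{a,\,r>0}\frac{\eta_a(-r)}rz_a^r\Big)e^{\Lam+\sum\eta_a}.
\end{multline}
\begin{lem}
The formulas $e_i[z]=\sum_s\Gamma_{\gamma_{i,s}}(z)$, $f_i[z]=-\sum_s\Gamma_{-\gamma_{i,s}}(z)$,
$h_{i,r}=\sum_s\gamma_{i,s}(r)$ and $K=L$ define an action of $\Lhs$ on $\Fock$.
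\end{lem}
\proof
All relations except the Serre relations follow from the properties just listed and (\ref{sums}).
Let $(\gamma,\gamma)=2$ and $(\gamma,\gamma')=-m\le0$. The $k$-fold commutators of modes of $\Gamma_\gamma$ with
$\Gamma_{\gamma'}(y)$ are residues at $u_1=\ldots=u_k=0$, where $u_c=z_c-y$, of
$$
\prod_{c<c'}(u_c-u_{c'})^2\prod_cu_c^{-m}
$$
times a power series in the $u_c$. For $k>m$ every monomial of this expression has total degree
at least $k(k-1)-km>-k$, so the residues vanish.

Now fix $\gamma_{j,s'}$ and consider a commutator with $1-a_{ij}$ modes of the commuting fields
$\Gamma_{\gamma_{i,s}}$. By (\ref{sums}) some $s$ occurs more than $-(\gamma_{i,s},\gamma_{j,s'})$ times,
so the commutator is zero. The same argument applies to the $f_i$.
\endpf
\begin{defn}
$D(\nn)=U(\Ls)\,e^\Lam\subset\Fock$.
\end{defn}
Enlarging $L$ replaces $\Fock$ by its tensor product with a second Fock space, for which $\Lam=0$.
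The vector $e^0$ in that space is killed by $\Ls$. Hence $D(\nn)$ does not depend on $L$.
We give $\gamma_1(-r_1)\cdots\gamma_a(-r_a)\,e^{\Lam-\eta}$ the degree
\begin{equation}\label{fockdegree}
\Lam(\eta)-\tfrac12(\eta,\eta)-r_1-\ldots-r_a .
\end{equation}
Then $\Fock$ is a graded $\Lhs$-module.

\subsection{Fusion products}
Let $N^1,\ldots,N^r$ be graded $\Ls$-modules with finite dimensional weight spaces, generated over $\Ln$ by
highest weight vectors $v_1,\ldots,v_r$. Let $c_1,\ldots,c_r\in\bc$ be pairwise distinct, and put
$$
N=\varphi_{c_1}^*N^1\otimes\cdots\otimes\varphi_{c_r}^*N^r,\qquad v=v_1\otimes\cdots\otimes v_r .
$$
Then $N=U(\Ln)v$. Indeed, on finitely many weight spaces of $\varphi_{c_a}^*N^a$ the operator $f_i(g)$ depends only
on $g$ modulo a power of $t-c_a$. By the Chinese remainder theorem, the $f_i(g)$ therefore include the operators $f_{i,s}$ of each
single factor, on any given finite set of weight spaces.

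Let $N_{\le s}$ be the span of the vectors $uv$ with $u\in U(\Ls)$ of degree at most $s$.
The associated graded module is the {\it fusion product} $N^1*\cdots*N^r$ of \cite{FeL}. Its character at $q=1$ is $\prod_a\ch N^a$.

\subsection{Fermionic sums}
The coefficients of $Z_\nn$, as a power series in the $x_i$, are rational functions of $q$.
Unless stated otherwise we expand them in powers of $q^{-1}$.
\begin{lem}\label{ratio}
\begin{enumerate}
\item $Z_\nn/Z_0$ has coefficients in $\bz[q^{\pm1}]$, and its value at $q=1$ is multiplicative in $\nn$.
\item The series $Z_0|_{x_i\mapsto qx_i}/Z_0$ has coefficients in $\bz[q^{\pm1}]$.
\end{enumerate}
\end{lem}
\proof
A given coefficient involves only finitely many indices $a=(i,k)$, so we may restrict to a finite set of them. Put
$$
Z(y)=\sum_mq^{-\frac12mBm}\prod_a\frac{y_a^{m_a}}{(q^{-1})_{m_a}},\qquad R_c(y)=\frac{Z(q^cy)}{Z(y)},
$$
where $c=(c_a)$ is an integer vector and $q^cy=(q^{c_a}y_a)$. Let $\mathbf e_a$ be a unit vector. Comparing coefficients gives
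$Z(y)-Z(q^{-\mathbf e_a}y)=q^{-B_{aa}/2}y_aZ(q^{-B\mathbf e_a}y)$. Hence
$$
R_{-\mathbf e_a}=1-q^{-B_{aa}/2}\,y_aR_{-B\mathbf e_a},\qquad R_{c+c'}(y)=R_c(q^{c'}y)\,R_{c'}(y).
$$
Suppose that all $R_c$ have coefficients in $\bz[q^{\pm1}]$ up to degree $N$ in $y$. The first equation gives
the same for the $R_{-\mathbf e_a}$ up to degree $N+1$, and the second one then gives it for all $R_c$.
So all coefficients lie in $\bz[q^{\pm1}]$, and $R_{c+c'}=R_cR_{c'}$ at $q=1$.
Now put $y_{i,k}=x_i^k$. Take $c=(p_{i,k})$ for the first claim, and $c_{j,k}=\delta_{ij}k$ for the second.
\endpf

\section{Connections between the modules}\label{connections}
\subsection{Quotients}
\begin{lem}\label{quot}
There are graded surjections $W'(\nn)\to W(\nn)\to D(\nn)$ with $v\mapsto v\mapsto e^\Lam$.
\end{lem}
\proof
The first map is onto since $W(\nn)=U(\Ln)v$. For the second, the relations for $e_{i,r}$ and $h_{i,r}$ hold
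because $\Lam(\gamma_{i,s})\ge0$ and $\sum_s\Lam(\gamma_{i,s})=\lam_i$.
By (\ref{product}), only products over $k$ distinct layers contribute to $f_i[z]^ke^\Lam$. By (\ref{Lamsum}),
this series therefore has a pole of order at most $p_{i,k}$ at $z=0$.
The difference $f_i[z]-f_i^+[z]$ is a power series which commutes with $f_i[z]$, and $p_{i,k}$ is nondecreasing in $k$.
So $f_i^+[z]^ke^\Lam$ also has a pole of order at most $p_{i,k}$. This is (\ref{rel}).
\endpf
We shall study the induced module
$$
M(\nn)=U(\Lhn)\otimes_{U(\Ln)}W'(\nn).
$$
By Lemma~\ref{quot} there is a graded $\Lhn$-homomorphism $\psi:M(\nn)\to\Fock$ with $\psi(v)=e^\Lam$.
By Lemma~\ref{inject} and the Poincar\'e--Birkhoff--Witt theorem, $W'(\nn)$ embeds in $M(\nn)$. Since $W'(0)=\bc$, the same theorem gives
an isomorphism of bigraded vector spaces
\begin{equation}\label{pbw}
M(\nn)\simeq M(0)\otimes W'(\nn).
\end{equation}

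\subsection{Reduction to $\mathfrak{sl}_2$}
\begin{lem}\label{wheel}
Let $i\ne j$ and $m=-a_{ij}$. If $k\ge1$ and $k+s>m$, then
\begin{equation}\label{wheeleq}
\sum_{r_1+\ldots+r_k=s}\Res_{z_1,\ldots,z_k}\prod_{c=1}^k(z_c-y)^{r_c}\,
\ad f_i[z_1]\cdots\ad f_i[z_k]\,(f_j[y])=0 .
\end{equation}
Moreover, $(z-y)^m\,[f_i[z],f_j[y]]=0$.
\end{lem}
\proof
Let $\mathfrak{sl}_2\otimes\bc[u]$ act on $\Lhs[[y^{\pm1}]]$, with $f\otimes u^r$ acting by $\ad f_i((t-y)^r)$, and likewise
for $e$ and $h$. Since $[h_{i,p},f_j[y]]=m\,y^pf_j[y]$, the vector $w=f_j[y]$ satisfies the hypotheses of
Lemma~\ref{garland}. This gives (\ref{wheeleq}).

For $p\in\bz$ put $Y_p=\Res_zz^p(z-y)^m[f_i[z],f_j[y]]$. The case $k=1$, $s=m$ says that $Y_0=0$.
Then $0=[h_{i,p},Y_0]=-2Y_p+m\,y^pY_0$, so all $Y_p$ vanish.
\endpf

\subsection{Matrix coefficients}
Fix $\beta$ and put $|\beta|=\sum\beta_i$. Introduce variables $z_{i,a}$, $1\le a\le\beta_i$, and call $i$ the {\it colour}
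of $z_{i,a}$. For a linear form $\phi$ on $M(\nn)_{\beta,d}$, extended by zero to the other components, consider the series
\begin{equation}\label{corr}
\Big\langle\phi,\prod_{i,a}f_i[z_{i,a}]\,v\Big\rangle,
\end{equation}
with the factors in any order.

The fields $f_i[z]$ are mutually local by Lemma~\ref{wheel}, and $f_i[z]v$ has a pole of finite order. By induction,
$f_i[z]w$ has a pole of finite order for all $w\in M(\nn)$. Multiply (\ref{corr}) by a sufficiently high power of
the product of all differences of variables of distinct colours. The result is independent of the order of the factors,
so its exponents in each variable are bounded below. It is also homogeneous, so it is a Laurent polynomial.
Thus the series (\ref{corr}), for the various orders, are the expansions of one rational function $F_\phi$. This function
has degree $-d-|\beta|$, and it determines $\phi$.

\begin{defn}
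$\cF(\beta)$ is the span of the homogeneous rational functions $F$ in the $z_{i,a}$ with the following properties.
\begin{enumerate}
\item $F$ is symmetric in the variables of each colour. It has poles only along $z_{i,a}=0$ and along
$z_{i,a}=z_{j,b}$ with $i\ne j$.
\item For all $i$ and $k$, after the substitution $z_{i,1}=\ldots=z_{i,k}=z$ the pole along $z=z_{j,b}$ $(j\ne i)$ has order at most
$-a_{ij}$, and the pole along $z=0$ has order at most $p_{i,k}$.
\end{enumerate}
\end{defn}
\begin{prop}\label{member}
$F_\phi\in\cF(\beta)$.
\end{prop}
\proof
Only the second property needs proof. Let $y=z_{j,b}$ and $u_c=z_{i,c}-y$ for $1\le c\le k$. There are no poles
between variables of the same colour. So $F_\phi$ has a Laurent expansion in $u_1,\ldots,u_k$ which does not depend on the order in which
we expand.

Let $S\subset\{1,\ldots,k\}$ be nonempty. In (\ref{corr}) place the fields with the variables $y$ and $z_{i,c}$, $c\in S$,
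next to $v$. Take the residue in $z_{i,c}$ of a commutator with $f_i[z_{i,c}]$. This is the difference of
the integrals over circles just outside and just inside $|z_{i,c}|=|y|$, so it is the residue at $z_{i,c}=y$.
Hence (\ref{wheeleq}) says the following. If $|S|+s>-a_{ij}$, then the sum of the coefficients of the monomials
$$
\prod_{c\in S}u_c^{-r_c-1},\qquad r_c\ge0,\quad\sum_{c\in S}r_c=s,
$$
in $F_\phi$ is zero, as a function of all the other variables.

Write $F_\phi=\sum_SF_S$, where $F_S$ collects the monomials in $u_1,\ldots,u_k$ whose negative exponents occur exactly at $c\in S$.
By what we have just shown, each $F_S$ has a pole of order at most $-a_{ij}$ after the substitution $u_1=\ldots=u_k=u$.

At the origin we take $u_c=z_{i,c}$ and use (\ref{rel}) in place of (\ref{wheeleq}). The pole of $F_S$ then has order at most
$p_{i,|S|}\le p_{i,k}$.
\endpf

\subsection{The upper bound}
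Let $\pi=(\pi^i)_{i\in I}$ be a tuple of partitions with $|\pi^i|=\beta_i$. Let $m_{i,k}$ be the number of rows of length $k$ in $\pi^i$;
we say that these rows have {\it type} $(i,k)$. Distribute the variables of colour $i$ over the boxes of $\pi^i$. Let
$\rho_\pi F$ be obtained from $F$ by setting all variables in a row $c$ equal to a new variable $y_c$.

Order the partitions of each $\beta_i$ lexicographically, and the tuples $\pi$ lexicographically with respect to some order on $I$. Put
$$
\cF_\pi=\{F\in\cF(\beta):\rho_{\pi'}F=0\text{ for all }\pi'>\pi\}.
$$
For the smallest $\pi$ the map $\rho_\pi$ is the identity. So the $\cF_\pi$ form a finite filtration of $\cF(\beta)$, whose
successive quotients are the spaces $\rho_\pi\cF_\pi$.

Writing $(i,k)$ and $(j,l)$ for the types of the rows $c$ and $c'$, we put
$$
\Theta_\pi=\prod_cy_c^{-p_{i,k}}\prod_{c<c'}(y_c-y_{c'})^{B_{ik,jl}}.
$$
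Let $\mathcal P_\pi$ be the ring of polynomials in the $y_c$ which are symmetric in the rows of each type.
\begin{lem}\label{upper}
$\rho_\pi\cF_\pi\subset\mathcal P_\pi\Theta_\pi$.
\end{lem}
\proof
Let $F\in\cF_\pi$. The pole of $\rho_\pi F$ along $y_c=0$ has order at most $p_{i,k}$ by definition.

Let $c,c'$ have types $(i,k)$ and $(j,l)$ with $i\ne j$. Specialize the row $c$ first. Each of the $l$ variables of the row $c'$ then
contributes a pole of order at most $-a_{ij}$. Exchanging the roles of the two rows, we find that the pole along $y_c=y_{c'}$ has order at most
$\min(-la_{ij},-ka_{ji})=-B_{ik,jl}$.

Now let $i=j$ and $k\ge l$. Specialize all rows except $c'$, and let $z$ be one of the $l$ variables in $c'$. Setting $z=y_c$
gives $\rho_{\pi'}F$, where $\pi'$ has a row of length $k+1$ and $l-1$ rows of length one in place of $c$ and $c'$.
As $\pi'>\pi$, this is zero. A symmetric function of $k+1$ variables which vanishes on the full diagonal has vanishing
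first derivatives there. So the zero at $z=y_c$ is at least double. This holds for each of the $l$ variables, so $\rho_\pi F$ vanishes along
$y_c=y_{c'}$ to order at least $2l=B_{ik,il}$.

Thus $\rho_\pi F/\Theta_\pi$ is a polynomial. It lies in $\mathcal P_\pi$ because $\rho_\pi F$ and $\Theta_\pi$ are both symmetric in the rows of each type.
\endpf
Since $B_{ik,ik}=2k$, the degree of $\Theta_\pi$ is $\frac12mBm-|\beta|-\sum p_{i,k}m_{i,k}$. Let us count a function of degree
$-d-|\beta|$ with the weight $q^d$. Then $\mathcal P_\pi\Theta_\pi$ contributes exactly the term of (\ref{Zn}) indexed by $m$.

\subsection{The lower bound}
\begin{lem}\label{lower}
Suppose that $L\ge d_i\beta_i$ for all $i$. For every $\pi$ and every homogeneous $P\in\mathcal P_\pi$ there is a homogeneous linear form
$\chi$ on $\Fock$ such that $F_{\chi\circ\psi}\in\cF_\pi$ and $\rho_\pi F_{\chi\circ\psi}=P\,\Theta_\pi$.
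\end{lem}
\proof
Let $\nu_{i,s}$ be the length of the $s$-th column of $\pi^i$, and put $\eta=\sum\nu_{i,s}\gamma_{i,s}$. Let $\chi$ extract
the coefficient of some monomial in the summand of $\Fock$ containing $e^{\Lam-\eta}$. Then $F=F_{\chi\circ\psi}$ is a sum over all ways of
assigning the variables of colour $i$ to the layers $(i,s)$, with $\nu_{i,s}$ variables in the layer $(i,s)$.

By (\ref{product}), the term of a given assignment is
\begin{equation}\label{term}
\pm\,G\cdot\prod_{a<b}(z_a-z_b)^{(\gamma_a,\gamma_b)}\prod_az_a^{-\Lam(\gamma_a)} .
\end{equation}
Here $\gamma_a$ is the basis vector belonging to the layer of $z_a$, and $G$ is a nonzero multiple of a monomial in the power sums of the
individual layers. Every such monomial occurs for some $\chi$. By locality, permuting the variables of one colour permutes
the terms (\ref{term}) without changing signs.

The term (\ref{term}) vanishes when two variables in the same layer are set equal. So it survives $\rho_{\pi'}$ only if the
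variables in each row of $\pi'$ lie in distinct layers. In that case we obtain, for each $i$, a $0$--$1$ matrix whose row sums are the
parts of $\pi'^{\,i}$ and whose column sums are the $\nu_{i,s}$. The first $a$ rows of such a matrix contain at most
$\sum_s\min(a,\nu_{i,s})=\pi^i_1+\ldots+\pi^i_a$ ones. Hence $\pi'^{\,i}\le\pi^i$ in the dominance order for all $i$, and so $F\in\cF_\pi$.

For $\pi'=\pi$ all these inequalities are equalities. This forces a row of length $k$ to occupy the layers $1,\ldots,k$. The
surviving terms differ by permutations inside the rows, so they become equal under $\rho_\pi$. By (\ref{sums}) and (\ref{Lamsum}),
$\rho_\pi F$ is a nonzero multiple of $\overline G\,\Theta_\pi$. Here $\overline G$ is the monomial obtained from $G$ by
replacing the power sums of the layer $(i,s)$ by those of the $y_c$ of type $(i,k)$, $k\ge s$. These power sums generate $\mathcal P_\pi$,
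so a linear combination of the forms $\chi$ has the required property.
\endpf
We can now prove Theorems A and B.
\begin{thm}\label{main}
The maps $W'(\nn)\to W(\nn)\to D(\nn)$ are isomorphisms, and $\ch_qW(\nn)=Z_\nn/Z_0$.
\end{thm}
\proof
Fix $\beta$ and choose $L$ as in Lemma~\ref{lower}. By Proposition~\ref{member}, the graded dual of $M(\nn)_\beta$ embeds in
$\cF(\beta)$. By Lemmas~\ref{upper} and~\ref{lower}, the forms $\chi\circ\psi$ already give all of $\cF(\beta)$, and
$\rho_\pi\cF_\pi=\mathcal P_\pi\Theta_\pi$ for every $\pi$. Hence $\psi$ is injective on $M(\nn)_\beta$, and
$\ch_qM(\nn)=Z_\nn$.

The restriction of $\psi$ to $W'(\nn)$ is the composition of the surjections in Lemma~\ref{quot}, and $D(\nn)$ does not depend
on $L$. So both surjections are isomorphisms. Finally, (\ref{pbw}) gives $Z_\nn=Z_0\cdot\ch_qW(\nn)$. The weight spaces of $W(\nn)$ are finite
dimensional by Lemma~\ref{ratio}.
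\endpf

\subsection{The modules $W(\nn)$ as fusion modules}
\begin{thm}\label{fusion}
Let $\nn=\nn^1+\ldots+\nn^r$ and let $c_1,\ldots,c_r$ be pairwise distinct. Then
$W(\nn)\simeq W(\nn^1)*\cdots*W(\nn^r)$.
\end{thm}
\proof
By Theorem~\ref{main} and Lemma~\ref{ratio}, both sides have the same character at $q=1$. So it suffices to check the relations of
$W(\nn)$ in the fusion product. Let $v$ be the generator of $N=\bigotimes_a\varphi_{c_a}^*W(\nn^a)$. It is killed by the $e_{i,s}$, and
$h_{i,s}v\in\bc v=N_{\le0}\cap N_0$. So the relations for $e_{i,s}$ and $h_{i,s}$ hold in the associated graded module.

On the $a$-th factor of $N$ the series $f_i^+[z]$ acts as $f_i^+[z-c_a]$. Let $p^a_{i,k}$ be the numbers (\ref{Bp}) for $\nn^a$. Then $f_i^+[z]^kv$
is the expansion at infinity of a rational function whose only poles are at the $c_a$, of order at most $p^a_{i,k}$. Thus
$$
\prod_a(z-c_a)^{p^a_{i,k}}\cdot\sum_{s\ge0}X_i(k,s)v\,z^{-k-s}
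$$
is a polynomial in $z$. The first factor is monic of degree $p_{i,k}$. For $k+s>p_{i,k}$, the vanishing of the coefficient of
$z^{p_{i,k}-k-s}$ expresses $X_i(k,s)v$ through the $X_i(k,s')v$ with $s'<s$. So $X_i(k,s)v\in N_{\le s-1}$, which is (\ref{rel}) in the fusion
product.
\endpf
Let $\lam=\lam^1+\ldots+\lam^r$ be a sum of dominant weights, and let $c_1,\ldots,c_r$ be pairwise distinct. The {\it local Weyl module}
for these data is generated by a vector $v$ with
$$
e_{i,s}v=0,\qquad h_{i,s}v=\sum_a\lam^a_ic_a^s\,v,\qquad f_{i,0}^{\lam_i+1}v=0 .
$$
\begin{coro}
The local Weyl module is isomorphic to $\bigotimes_a\varphi_{c_a}^*W(\lam^a)$, and its character is $\prod_i(\ch W(\om_i))^{\lam_i}$.
\end{coro}
\proof
It maps onto the tensor product, and its associated graded module for the degree filtration is a quotient of $W(\lam)$.
By Theorem~\ref{fusion}, the tensor product and $W(\lam)$ both have the stated character.
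\endpf

\subsection{The symmetric case}\label{symmetric}
In this section $C$ is symmetric, $d_i=1$, and $\lam$ is a dominant weight. We take $L=1$, so that $\widetilde Q$ is the root lattice with basis
$\gamma_i=\gamma_{i,1}$, and $\Lam=\lam$. Put
$$
d(\beta)=\sum_i\lam_i\beta_i-\frac12\sum_{i,j}a_{ij}\beta_i\beta_j .
$$
We use the following known results. All homology has complex coefficients.

(Q) The quiver variety $\mathfrak M(\beta,\lam)$ is empty, or smooth and connected of dimension $2d(\beta)$. It retracts onto the projective variety
$\mathfrak L(\beta,\lam)$. Place $H_{2d(\beta)-2j}(\mathfrak L(\beta,\lam))$ in degree $j$. Then
$H=\bigoplus_\beta H_*(\mathfrak L(\beta,\lam))$ is a graded $\Ls$-module generated by the class of the point $\mathfrak L(0,\lam)$.
Up to a sign independent of $r$, the element $f_{i,r}$ acts by the Hecke correspondence, capped with the $r$-th power of the first Chern class of its
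tautological line bundle \cite{Nak,V}, see also \cite{SVV}. By Hausel's formula \cite{Ha}, $\ch_qH=Z_\nn/Z_0$, where $\nn$ is the family defining $W(\lam)$.

(K) Let $R^\lam_\beta$ be the cyclotomic quiver Hecke algebra over $\bc$ with $Q_{ij}(u,v)=\pm(u-v)^{-a_{ij}}$ for $i\neq j$. We halve the usual degrees on its centre
and on its cocentre $T_\beta=R^\lam_\beta/[R^\lam_\beta,R^\lam_\beta]$, so that a dot has degree one. The algebra is symmetric, with a symmetrizing form
supported in degree $d(\beta)$. The space $T=\bigoplus_\beta T_\beta$ is a graded $\Ls$-module generated by the class of $1\in R^\lam_0$. Up to a sign independent of $r$,
the element $f_{i,r}$ acts by adding a strand of colour $i$ with $r$ dots \cite{SVV}.

Both $H$ and $T$ are quotients of $W(\lam)$. Indeed, the relations of $W(\lam)$ hold for their generators for reasons of weight and degree.

Let $\Xi=\bc[\xi_{i,r}:i\in I,\ r\ge1]$. We map $\xi_{i,r}$ to the $r$-th power sum of the Chern roots of the $i$-th tautological bundle in
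$H^*(\mathfrak M(\beta,\lam))$, and to the $r$-th power sum of the dots of colour $i$ in the centre of $R^\lam_\beta$. In this way $\Xi$ acts on $H$ and on $T$.
The description of the $f_{j,s}$ gives in both cases
\begin{equation}\label{xi}
[\xi_{i,r},f_{j,s}]=\delta_{ij}f_{j,r+s},\qquad\xi_{i,r}v=0 .
\end{equation}
On $\Fock$, the operators $\xi_{i,r}=-r\,\partial/\partial\gamma_i(-r)$ satisfy (\ref{xi}) with $v=e^\lam$. So they preserve $D=U(\Ln)e^\lam$.
By Theorem~\ref{main} we may identify $W(\lam)$ with $D$, and by (\ref{xi}) the surjections $D\to H$ and $D\to T$ are $\Xi$-linear.
\begin{thm}
\begin{enumerate}
\item The map $W(\lam)\to H$ is an isomorphism.
\item If $R^\lam_\beta\ne0$, then $W(\lam)_\beta\to T_\beta$ is an isomorphism. The maps from $\Xi$ to the centre of $R^\lam_\beta$ and to
$H^*(\mathfrak M(\beta,\lam))$ are surjective, and they have the same kernel.
\end{enumerate}
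\end{thm}
\proof
The first claim follows from Theorem~\ref{main} and Hausel's formula.

The space $D_\beta$ is a subspace of $\bc[\gamma_i(-r)]\,e^{\lam-\beta}$ which is stable under all partial derivatives. This has two consequences.
Every nonzero $\Xi$-submodule of $D_\beta$ contains $e^{\lam-\beta}$. And the dual $D_\beta^*$ is generated over $\Xi$ by the form which extracts the coefficient of
$e^{\lam-\beta}$. By (\ref{fockdegree}), $e^{\lam-\beta}$ spans the part of degree $d(\beta)$ of the ambient space.

Suppose that $R^\lam_\beta\ne0$. The symmetrizing form shows that $T_\beta$ is nonzero in degree $d(\beta)$. So the kernel of $D_\beta\to T_\beta$ does not
contain $e^{\lam-\beta}$, and hence it is zero.

The symmetrizing form identifies the centre of $R^\lam_\beta$ with $T_\beta^*=D_\beta^*$ as a $\Xi$-module. Likewise,
$H^*(\mathfrak M(\beta,\lam))=H_\beta^*=D_\beta^*$. In both cases the unit element corresponds to a nonzero form supported in degree $d(\beta)$, that is, to a generator of
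$D_\beta^*$. So both rings are equal to the quotient of $\Xi$ by the annihilator of $D_\beta$.
\endpf
This proves Corollaries B and C.

\section{Limit constructions}\label{limit}
Let $C$ again be an arbitrary symmetrizable matrix. We recover $U(\Ln)$ from the Weyl modules by letting the highest weight tend to infinity.
In this section rational functions are expanded at $q=0$.
\begin{thm}
The graded dimension of $\Ln_\beta$ is $A_\beta(q)/(1-q)$. Moreover $A_\beta\in\bn[q]$, and $A_\beta(0)=\dim\Lg_\beta$.
\end{thm}
\proof
By Theorem~\ref{main}, $W(\lam)$ is the quotient of $U(\Ln)$ by the left ideal generated by the $X_i(k,s)$ with $k+s>\lam_i$. Only those with
$k\le\beta_i$ contribute to the weight $\beta$, and they have degree $s>\lam_i-\beta_i$. Hence $\ch_qW(\lam)$ converges $q$-adically to $\ch_qU(\Ln)$
when all $\lam_i$ tend to infinity.

In (\ref{Zn}), the term indexed by $m$ depends on $\lam$ only through the factor $q^{\sum\lam_im_{i,k}}$. So $Z_\nn$ converges to $1$, and
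$$
\ch_qU(\Ln)=\frac1{Z_0}=\Exp\Big(\sum_\beta\frac{A_\beta(q)}{1-q}\,x^\beta\Big).
$$
The first claim now follows from the Poincar\'e--Birkhoff--Witt theorem.

Choose $i$ with $\beta_i\ne0$. Let $\partial$ be the derivation of $\Ls$ induced by $d/dt$. Let $\xi$ be the derivation with
$$
\xi f_{j,r}=\delta_{ij}f_{j,r+1},\qquad\xi e_{j,r}=-\delta_{ij}e_{j,r+1},\qquad\xi h_{j,r}=0 .
$$
Both respect the defining relations. On $\Ln_\beta$ we have $[\partial,\xi]=\beta_i$, and $\partial$ is locally nilpotent. Therefore
$\Ln_\beta=\bigoplus_{k\ge0}\xi^k\ker\partial$ with $\xi$ injective. So $A_\beta(q)$ is the graded dimension of the kernel of $\partial$ on $\Ln_\beta$, a power series with
nonnegative integer coefficients.

By (\ref{Adef}) we have
$$
\frac{Z_0|_{x_i\mapsto qx_i}}{Z_0}=\Exp\Big(\sum_\beta(1+q+\ldots+q^{\beta_i-1})A_\beta(q)\,x^\beta\Big).
$$
By Lemma~\ref{ratio}, $(1+q+\ldots+q^{\beta_i-1})A_\beta(q)$ is a Laurent polynomial. Since the coefficients of $A_\beta$ are nonnegative,
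$A_\beta$ is a polynomial.

Finally, the degree zero part of $\Ls$ is given by the Chevalley--Serre presentation. By the Gabber--Kac theorem \cite{GK} it is $[\Lg,\Lg]$, and so
$A_\beta(0)=\dim\Lg_\beta$.
\endpf
\begin{rem}\rm
For $i\ne j$ one finds $A_{\al_i+\al_j}=1+q+\ldots+q^{m-1}$, where $m=\min(-a_{ij},-a_{ji})$. In general, the kernel of
$\Ls\to[\Lg,\Lg]\otimes\bc[t]$ has graded dimension $(A_\beta(q)-A_\beta(0))/(1-q)$ in the weight $-\beta$.
\end{rem}

\end{document}
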